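\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{nosep,label=(\roman*)}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bG}{\mathsf bG}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dd}{\,\mathrm d}
\title{\textbf{The density finite products theorem in amenable groups}}
\author{Claude}
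\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the countably infinite amenable groups in which every set of positive upper Banach density contains, for every $k$, a translate of the set of ordered products of at most $k$ terms of some injective sequence. They are the groups in whose Bohr compactification the $n$th powers have positive Haar measure for every $n$.
\end{abstract}

\section{Introduction}

Settling a conjecture of Erd\H{o}s, Kra, Moreira, Richter and Robertson~\cite{BBt} showed that every subset of $\N$ with positive upper Banach density contains a translate of the set of sums of two distinct elements of an infinite set. They later did the same for sums of up to $k$ elements~\cite{FS}. Their survey~\cite[Section 5]{survey} asks what becomes of such results in other groups.

Throughout, $G$ is a countably infinite amenable group and F{\o}lner sequences are left F{\o}lner sequences. A set $A\subset G$ has \emph{positive upper Banach density} if $\limsup_N|A\cap\Phi_N|/|\Phi_N|>0$ for some F{\o}lner sequence $\Phi$. For a sequence $b=(b_n)$ in $G$ we write
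\[
P_j(b)=\{b_{i_1}\cdots b_{i_j}:i_1<\dots<i_j\},\qquad P_{\le k}(b)=P_1(b)\cup\dots\cup P_k(b).
\]

\begin{question}\label{q}
For which $G$ does every set of positive upper Banach density contain, for each $k$, a set $tP_{\le k}(b)$ with $t\in G$ and $b$ injective?
\end{question}

For abelian groups the answer is known. After the cases $k=2$~\cite{CM} and $k=3$~\cite{AJ}, Ackelsberg, Jamneshan and Shalom~\cite{AJS} proved that the pattern of order $k$ is always present if $[G:jG]<\infty$ for all $j\le k$, a condition that Ackelsberg~\cite{Ack} had shown to be necessary. For non-abelian groups, Charamaras and Mountakis~\cite{CM} obtained products of two factors under a sufficient condition called square absolute continuity, and applied this to finitely generated virtually nilpotent groups. Minimally almost periodic groups are studied in~\cite{BCRZ}, and further recent work on infinite sumsets includes~\cite{LS,MP}. To our knowledge, no characterization was available even for two factors, and the case of three factors was open in the discrete Heisenberg group.

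Our main theorem answers Question~\ref{q}. Let $\iota\colon G\to\bG$ be the Bohr compactification. We write $m$ for the Haar probability measure on any compact group or homogeneous space.

\begin{theorem}\label{main}
The following are equivalent.
\begin{enumerate}
\item For every $A\subset G$ with positive upper Banach density and every $k\in\N$, there are $t\in A$ and an injective sequence $b$ with $tP_{\le k}(b)\subset A$.
\item For every $n\in\N$ we have $m(\{v^n:v\in\bG\})>0$.
\end{enumerate}
\end{theorem}

For $G=\Z$ this gives the density finite sums theorem of~\cite{FS}, and with it part (ii) of~\cite[Theorem 1.2]{BBt}. We also have sharp results for each single $k$. Call a nonzero Radon measure $\sigma$ on a compact group \emph{$k$-admissible} if its image under $v\mapsto v^j$ is at most $m$ for each $j=1,\dots,k$.

\begin{theorem}\label{exact}
For each $k\ge2$ the following are equivalent.
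\begin{enumerate}
\item Every $A\subset G$ with positive upper Banach density contains $tP_k(b)$ for some $t\in G$ and some injective $b$.
\item There is a $k$-admissible measure on $\bG$.
\end{enumerate}
For $k=2$, condition (ii) says that the squares in $\bG$ have positive Haar measure.
\end{theorem}

\begin{theorem}\label{fixed}
Let $k\ge2$, and suppose that $k\le3$ or that $G$ is nilpotent. The following are equivalent.
\begin{enumerate}
\item Every $A\subset G$ with positive upper Banach density contains $tP_{\le k}(b)$ for some $t\in G$ and some injective $b$.
\item Every neighborhood of the identity in $\bG$ carries a $k$-admissible measure.
\end{enumerate}
For nilpotent $G$, condition (ii) holds if and only if $G/G^p[G,G]$ is finite for every prime $p\le k$.
\end{theorem}

The abelian case of Theorem~\ref{fixed} is \cite[Theorem A]{AJS}. Among the non-abelian consequences is the following.

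\begin{corollary}\label{cor}
Statement (i) of Theorem~\ref{main} holds in every infinite, finitely generated, virtually nilpotent group.
\end{corollary}

Virtual nilpotence is not necessary. In $\mathbb Q\rtimes\Z$, with $\Z$ acting by doubling, every finite dimensional unitary representation is trivial on $\mathbb Q$, so this group has the same Bohr compactification as $\Z$ and Theorem~\ref{main} applies. Solvability is not sufficient. The proportion of squares in $(\Z/2)\wr(\Z/n)$ is at most $\frac1n\sum_{r=1}^n2^{-\gcd(r,n)}$, which tends to $0$ as $n$ runs through the primorials. Hence Theorem~\ref{exact}(i) fails in the lamplighter group already for $k=2$.

The proofs are ergodic. A \emph{system} $(X,\mu)$ is a compact metric space with an action of $G$ by homeomorphisms and an invariant Borel probability measure. A point is \emph{transitive for $\mu$} if its orbit meets every open set of positive measure. A \emph{group rotation} is a compact metrizable group $K$ with Haar measure, on which $G$ acts by left translation through a homomorphism with dense image. As in~\cite{BBt,FS}, a point $(x_0,\dots,x_J)$ is an \emph{Erd\H{o}s progression} if for every neighborhood $U$ of $(x_1,\dots,x_J)$ there are infinitely many $g\in G$ with $g(x_0,\dots,x_{J-1})\in U$.

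A \emph{joining} is a measure on $X^{J+1}$ that is invariant under the diagonal action and has all marginals equal to $\mu$. It is \emph{stationary} if $(x_0,\dots,x_{J-1})$ and $(x_1,\dots,x_J)$ have the same law. Given a factor map $\pi$ onto a group rotation $K$, the joining \emph{lies over} $v\in K$ if $\pi(x_j)=\pi(x_0)v^j$ almost surely for all $j$.

\begin{theorem}\label{dyn}
Let $(X,\mu)$ be an ergodic system whose Kronecker factor $\pi\colon X\to K$ is a group rotation, let $a$ be transitive for $\mu$, and let $J\in\N$.
\begin{enumerate}
\item Over every $v\in K$ there is an ergodic stationary joining on $X^{J+1}$.
\item Let $\sigma$ be a $J$-admissible measure on $K$. Then $\sigma$-almost every $v$ has the following property. If $\lambda$ is an ergodic stationary joining over $v$ and $U_0,\dots,U_J$ are open sets with $\lambda(U_0\times\dots\times U_J)>0$, then there are $t\in G$ and an Erd\H{o}s progression $(a,x_1,\dots,x_J)$ with $t(a,x_1,\dots,x_J)\in U_0\times\dots\times U_J$.
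\end{enumerate}
\end{theorem}

Section~\ref{sec:red} derives the combinatorial results from Theorem~\ref{dyn}, apart from the statements about nilpotent groups, which are treated in Section~\ref{sec:nil}. Theorem~\ref{dyn} is proved in Section~\ref{sec:dyn}, and Section~\ref{sec:outline} compares the method with earlier ones.

One case is left open.

\begin{conjecture}
The equivalence in Theorem~\ref{fixed} holds for all $G$ and all $k\ge2$.
\end{conjecture}

We prove that (i) implies (ii) in this generality. For the converse we would need a multiple recurrence theorem supplying stationary joinings with $\lambda(X\times E^k)>0$ whenever $\mu(E)>0$. We have not been able to prove one when $k\ge4$ and $G$ is arbitrary.

\section{Reduction to a dynamical statement}\label{sec:red}

\subsection{Powers in the Bohr compactification}

If $\bG$ has a $k$-admissible measure, then its $k$th powers have positive Haar measure. The first lemma provides a converse. With $n=2$ it proves the last sentence of Theorem~\ref{exact}.

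\begin{lemma}\label{powers}
If the $n$th powers in $\bG$ have positive measure, then there is a nonzero Radon measure on $\bG$ whose image under $v\mapsto v^j$ is at most $m$ for every divisor $j$ of $n$.
\end{lemma}

\begin{proof}
Let $\varepsilon$ be the measure of the set of $n$th powers and let $Q$ be a Lie quotient of $\bG$. The image of $G$ in $Q$ is dense, amenable and linear, so it is virtually solvable by the Tits alternative~\cite{Tits}. Hence the identity component $T$ of $Q$ is a torus. For $v\in Q$ and $z\in T$ we have $(vz)^j=v^jN_{v,j}(z)$, where $N_{v,j}$ is an endomorphism of $T$. Thus the $j$th power map either sends $vT$ to a null set, or sends it onto a component and preserves Haar measure. If the second alternative holds for $n$, then by comparing dimensions it holds for each divisor of $n$.

The $n$th powers in $Q$ have measure at least $\varepsilon$. For each component that is the full image of a component under the $n$th power map, choose one such preimage. Let $\sigma_Q$ be the restriction of $m$ to the chosen components. Its mass lies in $[\varepsilon,1]$. For $j\mid n$ the $j$th power map sends distinct chosen components to distinct components, so the image of $\sigma_Q$ is at most $m$. Lift each $\sigma_Q$ to $\bG$ and take a weak* cluster point along the directed set of Lie quotients. It has the required property because functions factoring through Lie quotients are dense in $C(\bG)$.
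\end{proof}

The counterexamples come from a construction of Straus, which was adapted to other groups in~\cite{Ack,BCRZ}. Recall that $\iota(\Phi_N)$ equidistributes in $\bG$ for every F{\o}lner sequence $\Phi$.

\begin{proposition}\label{straus}
Suppose that the nonempty closed set $V\subset\bG$ carries no $k$-admissible measure. For every F{\o}lner sequence $\Phi$ and $\varepsilon>0$ there is $A\subset G$ such that $|A\cap\Phi_N|\ge(1-\varepsilon)|\Phi_N|$ for all $N$, and $tP_k(b)\not\subset A$ whenever $t\in G$, $b$ is injective and $(\iota(b_n))$ has a cluster point in $V$.
\end{proposition}

\begin{proof}
For every $\delta>0$ there are continuous $\varphi_1,\dots,\varphi_k\ge0$ with $\sum_j\int\varphi_j\dd m\le\delta$ and $\sum_j\varphi_j(v^j)\ge1$ on $V$. Otherwise the minimax theorem gives a probability measure $\sigma$ on $V$ with $\int\sum_j\varphi_j(v^j)\dd\sigma\le1$ for all tuples satisfying the first inequality, and then $\delta\sigma$ is $k$-admissible.

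For $s\in\N$ apply this with $\delta<\varepsilon4^{-s}/2k$, and let $O_s$ be the open set where $\sum_j\varphi_j>1/2k$. For each $v\in V$, one of $v,\dots,v^k$ lies in $O_s$. Enumerate $G=\{t_1,t_2,\dots\}$. By equidistribution, $t_i\iota^{-1}(O_s)$ has upper density less than $\varepsilon4^{-s}$ along $\Phi$. So it has a cofinite subset $R_{i,s}$ with $|R_{i,s}\cap\Phi_N|\le\varepsilon4^{-s}|\Phi_N|$ for all $N$. Let $A$ be the complement of $\bigcup_{i\le s}R_{i,s}$. The density bound follows from $\sum_ss4^{-s}<1$.

Let $v\in V$ be a cluster point of $(\iota(b_n))$. Choose $j\le k$ with $v^j\in O_s$ for infinitely many $s$. Write $tb_1\cdots b_{k-j}=t_i$ and fix such an $s\ge i$. Taking the remaining $j$ factors with $\iota(b_n)$ near $v$ produces infinitely many elements of $tP_k(b)$ in $t_i\iota^{-1}(O_s)$. One of them lies in $R_{i,s}$.
\end{proof}

\begin{proof}[Proof that (i) implies (ii) in Theorems~\ref{main}, \ref{exact} and~\ref{fixed}]
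For the first two theorems take $V=\bG$ in Proposition~\ref{straus}. For the third, suppose that a closed neighborhood $V$ of the identity carries no $k$-admissible measure. Choose a nonempty open $O$ with $O^{-1}O\subset V$, and let $A$ be given by the proposition with $\varepsilon<m(O)$. Then $A'=A\cap\iota^{-1}(O)$ has positive upper Banach density. If $tP_{\le k}(b)\subset A'$, then $tb_1$ and $tb_1b_n$ lie in $\iota^{-1}(O)$ for $n\ge2$. Hence $\iota(b_n)\in V$, and $b$ cannot be injective.
\end{proof}

\subsection{From Erd\H{o}s progressions to product sets}

The next lemma is \cite[Theorem 2.2]{BBt}, in the form used in~\cite{FS}, written multiplicatively.

\begin{lemma}\label{greedy}
If $(x_0,\dots,x_J)$ is an Erd\H{o}s progression and $U_j\ni x_j$ is open for $1\le j\le J$, then there is an injective $b$ with $gx_0\in U_j$ for all $1\le j\le J$ and $g\in P_j(b)$.
\end{lemma}

\begin{proof}
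Put $U_j^0=U_j$. Given open neighborhoods $U_j^{n-1}$ of $x_j$, choose $b_n\notin\{b_1,\dots,b_{n-1}\}$ with $b_nx_{j-1}\in U_j^{n-1}$ for all $j$. Set $U_J^n=U_J$ and $U_j^n=U_j^{n-1}\cap b_n^{-1}U_{j+1}^{n-1}$ for $j<J$. These are again open neighborhoods of the $x_j$. Induction on $j$ gives $b_{i_1}\cdots b_{i_j}x_0\in U_j^{i_1-1}$ whenever $i_1<\dots<i_j$.
\end{proof}

We use the following correspondence principle, proved at the end of Section~\ref{sec:lift}.

\begin{proposition}\label{corr}
If $A\subset G$ has positive upper Banach density, then there are $(X,\mu)$, $K$ and $a$ as in Theorem~\ref{dyn}, and an open set $E$ with $\mu(E)>0$, such that $A=\{g:ga\in E\}$.
\end{proposition}

The group $K$ is a quotient of $\bG$, and $k$-admissible measures project to $k$-admissible measures. Let $z\mapsto\eta_z$ be the disintegration of $\mu$ over $K$. For $u\in K$ put
\begin{equation}\label{xi}
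\xi_u=\int_K\eta_z\times\eta_{zu}\dd m(z).
\end{equation}
Then $\mu\times\mu=\int\xi_u\dd m(u)$, and $\xi_u$ is ergodic for almost every $u$ (see Lemma~\ref{regular}).

\begin{proof}[Proof that (ii) implies (i) in Theorems~\ref{main} and~\ref{exact}, and in Theorem~\ref{fixed} for $k\le3$]
Fix $A$ and apply Proposition~\ref{corr}.

For Theorem~\ref{exact}, take $J=k$ in Theorem~\ref{dyn}. Every joining gives $X^k\times E$ positive measure. We obtain $t$ and an Erd\H{o}s progression $(a,x_1,\dots,x_k)$ with $x_k\in t^{-1}E$, and Lemma~\ref{greedy} gives $tP_k(b)\subset A$.

For Theorem~\ref{main}, use Szemer\'edi's theorem~\cite{Sz} to choose $J$ so that every subset of $\{0,\dots,J\}$ with at least $\mu(E)(J+1)$ elements contains an arithmetic progression of length $k+1$. Lemma~\ref{powers} with $n=J!$ gives a $J$-admissible measure. Fix $v$ as in Theorem~\ref{dyn}(ii) and an ergodic stationary joining $\lambda$ over $v$. With positive probability, $\{j:x_j\in E\}$ has at least $\mu(E)(J+1)$ elements. By stationarity there is therefore $d\in\N$ with $kd\le J$ and
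\[
\lambda(\{x_0,x_d,\dots,x_{kd}\in E\})>0.
\]
Theorem~\ref{dyn} and Lemma~\ref{greedy} now give $t\in A$ and an injective sequence $h$ with $tP_{jd}(h)\subset A$ for $j=1,\dots,k$. After passing to a subsequence of $h$, the elements $b_n=h_{(n-1)d+1}\cdots h_{nd}$ are distinct. Since $P_j(b)\subset P_{jd}(h)$, we are done.

For Theorem~\ref{fixed} with $k\in\{2,3\}$, consider $\tau_v=\int\eta_z\times\dots\times\eta_{zv^{k-1}}\dd m(z)$ on $X^k$. By continuity of translation in $L^1(K)$, we have $\tau_v(E^k)>0$ for $v$ near the identity. By (ii) we can choose such a $v$ for which $\xi_v$ is ergodic and Theorem~\ref{dyn}(ii) holds with $J=k$. Both marginals of $\tau_v$ on $k-1$ consecutive coordinates equal the same ergodic measure, namely $\mu$ or $\xi_v$. Hence $\tau_v$ has a stationary ergodic component $\tau$ over $v$ with $\tau(E^k)>0$. Join two copies of $\tau$ relatively independently along the common marginal. A typical ergodic component $\lambda$ of the result is a stationary joining on $X^{k+1}$ over $v$ with $\lambda(X\times E^k)=\tau(E^k)>0$. Apply Theorem~\ref{dyn} and Lemma~\ref{greedy}.
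\end{proof}

\section{Proof of the dynamical statement}\label{sec:dyn}

\subsection{Outline of the proof}\label{sec:outline}

Let $\lambda$ be an ergodic stationary joining. As in~\cite{BBt}, the point $(a,x_1,\dots,x_J)$ is an Erd\H{o}s progression as soon as it is transitive for $\lambda$ and $(x_1,\dots,x_J)$ lies in the support of the corresponding marginal. Both properties hold almost everywhere, but the first coordinate $a$ is prescribed. In~\cite{BBt,CM} this difficulty is handled on the Kronecker factor, and in~\cite{FS,AJ,AJS} it is handled by unique ergodicity in nilpotent systems. We know of no such structure theory for a general amenable group.

We instead construct $(x_1,\dots,x_J)$ one level at a time along a tower of compact extensions. At each level the two properties lift to a skew product. We then move the lifted point by a random element of the Mackey group, which leaves the joining unchanged. If this makes each single coordinate uniform in its fiber, Fubini's theorem lets us pass to the finer topology needed at the next level.

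The main task is to choose a tower in which each coordinate does become uniform. We do so in Section~\ref{sec:tower}, where Proposition~\ref{key} obtains this from information about the pairs $(x_0,x_j)$ alone. The hypothesis on powers in $K$ is exactly what makes these pairs typical for $\mu\times\mu$.

The definition of the tower is modeled on the recursive description of the factors of Host and Kra~\cite{HK}. Lifting the point $a$ by distality goes back, in this context, to Host~\cite{Host}. Li and Su~\cite{LS} also carry a support condition through an induction, using Kronecker factors and a stabilizer argument related to Lemma~\ref{lift}.

\subsection{A tower of factors}\label{sec:tower}

Functions are real-valued. Let $W$ be a standard probability space with a measure preserving action of $G$, and let $\cY$ be a factor. Write $\cK(W|\cY)$ for the largest compact extension of $\cY$ within $W$. We use the following facts from the theory of Mackey, Furstenberg and Zimmer; see~\cite{F,Zimmer}, \cite[Chapters 3 and 9]{Glasner} and \cite[Chapter 3]{KL}.

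\begin{enumerate}[label=(F\arabic*)]
\item A bounded $f$ is orthogonal to $\cK(W|\cY)$ if and only if the averages of $\|\E(f\cdot(f\circ g)\mid\cY)\|_2^2$ over $g\in\Phi_N$ tend to $0$. These averages always converge.
\item The factor $\cK(W|\cY)$ grows if $\cY$ is enlarged or $W$ is replaced by an extension.
\item If $W$ is ergodic, every factor between $\cY$ and $\cK(W|\cY)$ is a skew product $Y\times L/H$ with Haar measure on the fibers and action $g(y,w)=(gy,c(g,y)w)$. Here $L$ is a compact metrizable group, $H$ is a closed subgroup and $c$ is a cocycle. In particular, the Kronecker factor has the form $K/H$.
\item Let $(Y,\nu)$ be ergodic and let $c$ be a cocycle into $L$. There is an ergodic measure $\nu'$ on $Y\times L$ above $\nu$, and all others are its right translates $\nu'\kappa$ with $\kappa\in L$. The fiber measures of $\nu'$ are left translates of Haar measure on the \emph{Mackey group} $M=\{\kappa:\nu'\kappa=\nu'\}$. Every ergodic measure on $Y\times L/H$ above $\nu$ is the image of some $\nu'\kappa$, and if $\nu\times m$ is ergodic then it is the only one.
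\end{enumerate}

Let $\cD_0(W)$ be the invariant factor, let $\cD_{\alpha+1}(W)=\cK(W|\cD_\alpha(W))$, and take joins at limit ordinals. All ordinals below are countable.

\begin{lemma}\label{funct}
Let $f$ be a bounded Borel function on $W$ orthogonal to $\cD_\alpha(W)$.
\begin{enumerate}
\item If $W'$ is an extension of $W$, then $\cD_\alpha(W)\subset\cD_\alpha(W')$ and $f\perp\cD_\alpha(W')$.
\item If the measure on $W$ is an integral of invariant measures $\nu_u$, then $f\perp\cD_\alpha(W,\nu_u)$ for almost every $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $\alpha=0$ follows from the mean ergodic theorem, and the limit case is immediate. Assume the lemma for $\alpha$. The inclusion for $\alpha+1$ follows from (F2). For bounded $h$ put $\bar h=\E(h\mid\cD_\alpha(W))$. Applying the inductive hypothesis to $h-\bar h$ gives
\[
\|\E(h\mid\cD_\alpha(W'))\|_2\le\|\bar h\|_2
\quad\text{and}\quad
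\|\E(h\mid\cD_\alpha(W,\nu_u))\|_{L^2(\nu_u)}\le\|\bar h\|_{L^2(\nu_u)}
\]
for almost every $u$. Take $h=f\cdot(f\circ g)$ and use (F1), together with Fatou's lemma in case (ii).
\end{proof}

Now let $(X,\mu)$ be as in Theorem~\ref{dyn}. Choose $\theta$ with $\cD_{\theta+1}(X)=\cD_\theta(X)$, so that $\cD_\theta(X)$ is the maximal distal factor. Let $\Omega=X^\N$ with the product measure and the diagonal action.

\begin{definition}
An \emph{$\alpha$-slice} is a function $x\mapsto\int F(x,\omega)\varphi(\omega)\dd\omega$, where $F$ and $\varphi$ are bounded and $F$ is measurable with respect to $\cD_\alpha(X\times\Omega)$. Let $\cZ_\alpha$ be the factor of $X$ generated by the $\alpha$-slices.
\end{definition}

If $f\perp\cZ_\alpha$, then $f\otimes\varphi\perp\cD_\alpha(X\times\Omega)$ for all $\varphi$. Equivalently, $\cD_\alpha(X\times\Omega)$ is contained in the product of $\cZ_\alpha$ with the Borel $\sigma$-algebra of $\Omega$.

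\begin{lemma}\label{tower}
The factor $\cZ_0$ is the Kronecker factor, $\cZ_\alpha\subset\cZ_{\alpha+1}\subset\cK(X|\cZ_\alpha)$, and $\cZ_\alpha=\bigvee_{\beta<\alpha}\cZ_\beta$ at limit ordinals. Moreover, $\cZ_\theta=\cD_\theta(X)$.
\end{lemma}

\begin{proof}
If $f$ is orthogonal to the Kronecker factor, then the ergodic averages of $f\otimes\varphi$ tend to $0$, so $f$ is orthogonal to every $0$-slice. Conversely, if $(e_i)$ is an orthonormal basis of a finite dimensional invariant subspace, then $\sum_ie_i(x)e_i(\omega_1)$ is invariant and has each $e_i$ as a slice. Monotonicity and the limit case follow from the definition.

Suppose $f\perp\cK(X|\cZ_\alpha)$ and put $F=f\otimes\varphi$. By the containment noted above,
\[
\|\E(F\cdot(F\circ g)\mid\cD_\alpha(X\times\Omega))\|_2\le\|\varphi\|_\infty^2\,\|\E(f\cdot(f\circ g)\mid\cZ_\alpha)\|_2.
\]
By (F1) we get $F\perp\cD_{\alpha+1}(X\times\Omega)$, so $f$ is orthogonal to every $(\alpha+1)$-slice. Hence $\cZ_{\alpha+1}\subset\cK(X|\cZ_\alpha)$. Induction and (F2) now give $\cZ_\alpha\subset\cD_{\alpha+1}(X)$, while Lemma~\ref{funct} gives $\cD_\alpha(X)\subset\cZ_\alpha$. Take $\alpha=\theta$.
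\end{proof}

Call $u\in K$ \emph{regular} if the measure $\xi_u$ from \eqref{xi} is ergodic and
\begin{equation}\label{reg}
f'\otimes f\otimes\varphi\perp\cD_\alpha\big((X^2,\xi_u)\times\Omega\big)
\end{equation}
for all $\alpha\le\theta$ and all bounded $f',f,\varphi$ with $f\perp\cZ_\alpha$.

\begin{lemma}\label{regular}
Almost every $u\in K$ is regular.
\end{lemma}

\begin{proof}
Since $X\times\Omega$ is isomorphic to $\Omega$, relation \eqref{reg} holds with $\mu\times\mu$ in place of $\xi_u$. By Lemma~\ref{funct}(ii) it holds for almost every $u$. By density, only countably many triples of functions need to be checked. The case $\alpha=0$ and its mirror image show that, for almost every $u$, the invariant functions of $\xi_u$ come from $K\times K$. The image of $\xi_u$ there is the law of $(z,zu)$, which is ergodic.
\end{proof}

The next proposition is the reason for our choice of tower. It assumes nothing about the coordinates other than $x_0$ and $x_j$.

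\begin{proposition}\label{key}
Let $\lambda$ be a joining on $X^{J+1}$ under which $(x_0,x_j)$ has law $\xi_u$ with $u$ regular. Let $\alpha\le\theta$, and let $\mathcal A$ be the $\sigma$-algebra generated by $x_0$ and by the copies of $\cZ_\alpha$ in coordinates $1,\dots,J$. Then for all bounded $f$,
\[
\E_\lambda(f(x_j)\mid\mathcal A)=\E(f\mid\cZ_\alpha)(x_j).
\]
\end{proposition}

\begin{proof}
We may assume $f\perp\cZ_\alpha$. It suffices to show that $f(x_j)$ is orthogonal to $f'(x_0)\prod_{s=1}^nh_s(x_{l_s})$, where $f'$ is bounded, $1\le l_s\le J$, and each $h_s=\int F_s(\cdot,\omega)\varphi_s(\omega)\dd\omega$ is an $\alpha$-slice. Their inner product is the integral, over $W=(X^{J+1},\lambda)\times\Omega^n$, of
\[
\Big(f'(x_0)f(x_j)\prod_s\varphi_s(\omega_s)\Big)\cdot\prod_sF_s(x_{l_s},\omega_s).
\]
By Lemma~\ref{funct}(i), the last product is measurable with respect to $\cD_\alpha(W)$. The bracket is a function on the factor $(X^2,\xi_u)\times\Omega^n$, and $\Omega^n$ is isomorphic to $\Omega$. By \eqref{reg} and Lemma~\ref{funct}(i), the bracket is orthogonal to $\cD_\alpha(W)$.
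\end{proof}

\subsection{Lifting points to compact extensions}\label{sec:lift}

In this subsection $(X,\mu)$ is any ergodic system and $a\in X$. Let $Y$ be a standard Borel space with a second countable topology consisting of Borel sets, on which $G$ acts by homeomorphisms.

\begin{definition}
Let $\lambda$ be an invariant probability measure on $X\times Y^J$. A point $y\in Y^J$ is \emph{good} for $\lambda$ if
\begin{enumerate}[label=(G\arabic*)]
\item the orbit of $(a,y)$ meets every open set of positive $\lambda$-measure, and
\item $\lambda(X\times U)>0$ for every open $U\ni y$.
\end{enumerate}
\end{definition}

The good points form a Borel set. Let $c$ be a cocycle on $Y$ with values in a compact metrizable group $L$, such that each $c(g,\cdot)$ is continuous. Give $Y\times L$ the product topology. The group $L^J$ acts on $(Y\times L)^J$ on the right, and this action commutes with that of $G$.

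\begin{lemma}\label{lift}
Let $\lambda'$ be an ergodic measure on $X\times(Y\times L)^J$ that projects to $\lambda$. Above every point that is good for $\lambda$ there is a point that is good for $\lambda'$.
\end{lemma}

\begin{proof}
Let $y$ be good for $\lambda$ and let $\zeta^0$ be any point above $y$. By ergodicity, some point $p$ is transitive for $\lambda'$ and projects into the support of $\lambda$. Its projection is a limit of points $g_n(a,y)$. As $L^J$ is compact, a subsequence of $g_n(a,\zeta^0)$ converges to $p\kappa_0$ for some $\kappa_0\in L^J$. Hence $\zeta=\zeta^0\kappa_0^{-1}$ satisfies (G1).

Let $\Sigma$ be the support of the marginal of $\lambda'$ on $(Y\times L)^J$. By (G2) for $y$ and compactness of the fiber, $\zeta\kappa\in\Sigma$ for some $\kappa\in L^J$. By (G1) we have $\Sigma\subset\overline{G\zeta}$. Thus $\zeta\kappa\in\overline{G\zeta}$, and so $\zeta\kappa^{n+1}\in\overline{G\zeta\kappa^n}$ for every $n$. Since $\Sigma$ is closed and invariant, $\zeta\kappa^n\in\Sigma$ for all $n\ge1$. The identity is a cluster point of $(\kappa^n)$, so $\zeta\in\Sigma$. This is (G2).
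\end{proof}

Let $V=L/H$, and write $q$ for the maps induced by $L\to V$. Give $Y\times V$ a second topology, generated by a countable $G$-invariant algebra $\cB$ of Borel sets. Assume that for each $U\in\cB$ the sections $U_y=\{w:(y,w)\in U\}$ satisfy
\begin{equation}\label{sections}
y\mapsto1_{U_y}\text{ is continuous from }Y\text{ to }L^1(V).
\end{equation}

\begin{lemma}\label{random}
Let $\zeta$ be good for $\lambda'$. Let $\gamma$ be a probability measure on $L^J$ under which each $\kappa_jH$ has an absolutely continuous law on $V$. Then for $\gamma$-almost every $\kappa$, the point $q(\zeta\kappa)$ is good for $q(\lambda'\kappa)$ in the topology generated by $\cB$.
\end{lemma}

\begin{proof}
Fix an open $U_0\subset X$ and $U=U_1\times\dots\times U_J$ with $U_j\in\cB$. For Borel $S\subset L^J$ define
\[
\Gamma_S(\zeta')=\gamma(\{\kappa\in S:q(\zeta'\kappa)\in U\}).
\]
This function is continuous on $(Y\times L)^J$, by \eqref{sections}, continuity of translation in $L^1(V)$, and the assumption on $\gamma$. Fubini's theorem gives
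\begin{equation}\label{fubini}
\int1_{U_0}\otimes\Gamma_S\dd\lambda'=\int_Sq(\lambda'\kappa)(U_0\times U)\dd\gamma(\kappa).
\end{equation}

First let $S$ be the set of $\kappa$ such that $q(\lambda'\kappa)(U_0\times U)>0$ but the orbit of $(a,q(\zeta\kappa))$ misses $U_0\times U$. The orbit of $(a,\zeta)$ then misses the open set $U_0\times\{\Gamma_S>0\}$. By (G1) this set is null, and \eqref{fubini} gives $\gamma(S)=0$.

Next let $S$ be the set of $\kappa$ such that $q(\zeta\kappa)\in U$ but $q(\lambda'\kappa)(X\times U)=0$. By \eqref{fubini} with $U_0=X$, the function $\Gamma_S$ vanishes almost everywhere. By (G2) it vanishes at $\zeta$, where its value is $\gamma(S)$. Only countably many pairs $U_0,U$ need to be considered.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{corr}]
Let $G$ act on $\{0,1\}^G$ by $(gx)(h)=x(hg)$, and let $X_0$ be the orbit closure of $a_0=1_A$. Put $E_0=\{x\in X_0:x(1_G)=1\}$, so that $A=\{g:ga_0\in E_0\}$. A suitable limit of averages of $\delta_{ga_0}$ along a F{\o}lner sequence has an ergodic component $\mu_0$ with $\mu_0(E_0)>0$.

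Let $K/H$ be the Kronecker factor of $(X_0,\mu_0)$. Let $\mu$ be the relatively independent joining of $\mu_0$ and $m$ over $K/H$, on the space $X=X_0\times K$. Functions on $K$ are measurable with respect to $\cD_1(X)$ by (F2). If $f\perp\cD_1(X_0)$, then $f\perp\cD_1(X)$ by Lemma~\ref{funct}, and hence $f\otimes\varphi\perp\cD_1(X)$ for all bounded $\varphi$ on $K$. Therefore $\cD_1(X)$ is the factor $K$. It follows that $\mu$ is ergodic with Kronecker factor $K$. Lemma~\ref{lift}, with $Y$ a point and $J=1$, gives $z$ such that $a=(a_0,z)$ is transitive for $\mu$. Take $E=E_0\times K$.
\end{proof}

\subsection{Proof of Theorem~\ref{dyn}}

By Lemma~\ref{tower} and (F3), the factors $\cZ_\alpha$ with $\alpha\le\theta$ have models
\[
Y_\alpha=K\times\prod_{\beta<\alpha}V_\beta,\qquad V_\beta=L_\beta/H_\beta,
\]
where $Y_\alpha$ carries the product $\nu_\alpha$ of the Haar measures and $Y_{\beta+1}=Y_\beta\times V_\beta$ is a skew product with cocycle $c_\beta$. We make $c_\beta$ trivial on an invariant null set, so that the cocycle identity holds everywhere. For $\beta<\alpha$ and $y\in Y_\beta$, let $\nu_y^\alpha$ be the product of $\delta_y$ with the remaining Haar measures. Then $g\nu^\alpha_y=\nu^\alpha_{gy}$ for every $y$. Similarly, fix a disintegration $y\mapsto\mu_y$ of $\mu$ over $Y_\theta$ that is equivariant everywhere.

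For an ergodic joining $\rho$ on $Y_\theta^{J+1}$, put
\begin{equation}\label{tilde}
\tilde\rho=\int\mu_{y_0}\times\dots\times\mu_{y_J}\dd\rho(y).
\end{equation}
This joining is ergodic. Indeed, if $F=f_0\otimes\dots\otimes f_J$ with some $f_j\perp\cZ_\theta$, then (F1) and $\cK(X|\cZ_\theta)=\cZ_\theta$ show that the averages of $\int F\cdot(F\circ g)\dd\tilde\rho$ tend to $0$. So all invariant functions come from $\rho$. If $\rho$ is stationary or lies over $v$, then the same is true of $\tilde\rho$.

\begin{proof}[Proof of Theorem~\ref{dyn}(i)]
We construct compatible ergodic stationary joinings $\rho_\alpha$ on $Y_\alpha^{J+1}$. Let $\rho_0$ be the law of $(z,zv,\dots,zv^J)$, and take inverse limits at limit ordinals.

Given $\rho_\beta$, choose an ergodic lift $\rho'$ to $(Y_\beta\times L_\beta)^{J+1}$. Its marginals $\rho'_-$ and $\rho'_+$ on the first and last $J$ coordinates are ergodic lifts of the same measure. By (F4) we have $\rho'_-=\rho'_+\cdot(e_1,\dots,e_J)$ for some $e_j\in L_\beta$. Put $\kappa_0=1$ and $\kappa_j=e_j\kappa_{j-1}$. Then $\rho'\kappa$ is stationary, and we set $\rho_{\beta+1}=q(\rho'\kappa)$. Its marginals equal $\nu_{\beta+1}$ by the uniqueness in (F4). The joining $\tilde\rho_\theta$ is as required.
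\end{proof}

For part (ii), give each $Y_\alpha$ the topology generated by a countable $G$-invariant algebra $\cB_\alpha$ of Borel sets, chosen so that the following maps are continuous:
\begin{enumerate}[label=(T\arabic*)]
\item $c_\beta(g,\cdot)$ and $y\mapsto1_{U_y}\in L^1(V_\beta)$ on $Y_\beta$, for $g\in G$ and $U\in\cB_{\beta+1}$;
\item $y\mapsto\nu_y^\alpha(U)$ on $Y_\beta$, for $\beta<\alpha$ and $U\in\cB_\alpha$;
\item $y\mapsto\mu_y$ on $Y_\theta$, for the weak* topology.
\end{enumerate}
Each is a Borel map into a separable metric space, so it becomes continuous after adjoining countably many Borel sets. Adjoining these sets for all the maps, and repeating countably many times, produces the algebras.

\begin{proposition}\label{good}
Let $\sigma$ be $J$-admissible. For $\sigma$-almost every $v$, every joining $\lambda=\tilde\rho$ of the form \eqref{tilde} that lies over $v$ has a good point in $X^J$.
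\end{proposition}

\begin{proof}
Write $\lambda_\alpha$ for the image of $\lambda$ on $X\times Y_\alpha^J$.

\smallskip\noindent\emph{The Kronecker factor.}
View $K$ as an extension of the one-point space, where the only point is good for $\mu$ because $a$ is transitive. Apply Lemma~\ref{lift} to the law of $(x,\pi(x),\dots,\pi(x))$. Then apply Lemma~\ref{random} with $\gamma$ the normalized image of $\sigma$ under $v\mapsto(v,\dots,v^J)$. We find that for $\sigma$-almost every $v$, the law of $(x,\pi(x)v,\dots,\pi(x)v^J)$ has a good point $y^{(0)}\in Y_0^J$. By Lemma~\ref{regular} and admissibility, we may also assume that $v,\dots,v^J$ are regular. Fix such a $v$ and any $\lambda=\tilde\rho$ over $v$. Then $y^{(0)}$ is good for $\lambda_0$.

We claim that under $\lambda$ the pair $(x_0,x_j)$ has law $\xi_{v^j}$. The two laws agree on $Y_0^2$. If they agree on $Y_\beta^2$, then they agree on $Y_{\beta+1}^2$ by the uniqueness in (F4), since $\xi_{v^j}$ is ergodic and has Haar measure on the fibers $V_\beta^2$. Agreement passes to limit ordinals, and both laws are relatively independent over $Y_\theta$. This proves the claim, so Proposition~\ref{key} applies to $\lambda$ for every $j$.

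We now construct compatible random points $y^{(\alpha)}\in Y_\alpha^J$ for $\alpha\le\theta$ such that $y^{(\alpha)}$ is almost surely good for $\lambda_\alpha$, and
\begin{equation}\label{cond}
\text{for $\beta<\alpha$ and each $j$, the conditional law of $y_j^{(\alpha)}$ given $y^{(\beta)}$ is $\nu^\alpha_{y_j^{(\beta)}}$.}
\end{equation}

\smallskip\noindent\emph{Successor ordinals.}
By (F4) we have $\lambda_{\beta+1}=q(\lambda')$ for an ergodic measure $\lambda'$ on $X\times(Y_\beta\times L_\beta)^J$. Let $M\le L_\beta^J$ be its Mackey group. By Proposition~\ref{key}, the $j$th fiber coordinate is uniform on $V_\beta$, conditionally on the base point in $X\times Y_\beta^J$. By the description of the fiber measures in (F4), it follows that $\kappa_jH_\beta$ is uniform on $V_\beta$ when $\kappa$ is Haar distributed on $M$.

Lemma~\ref{lift} gives a point $\zeta$ above $y^{(\beta)}$ that is good for $\lambda'$. By the Jankov--von Neumann theorem~\cite[Theorem 18.1]{Kechris}, we may choose it as a measurable function of $y^{(\beta)}$. Put $y^{(\beta+1)}=q(\zeta\kappa)$, where $\kappa$ is an independent Haar distributed element of $M$. Since $\lambda'\kappa=\lambda'$, Lemma~\ref{random} shows that $y^{(\beta+1)}$ is almost surely good for $\lambda_{\beta+1}$. Each new fiber coordinate is uniform given $y^{(\beta)}$, which preserves \eqref{cond}.

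\smallskip\noindent\emph{Limit ordinals.}
Let $y^{(\alpha)}$ be the point determined by the $y^{(\beta)}$ with $\beta<\alpha$. Property \eqref{cond} persists. Fix an open $U_0\subset X$, sets $U_1,\dots,U_J\in\cB_\alpha$, and $0<\varepsilon<1/J$. Put
\[
U=\prod_{j=1}^JU_j,\qquad U^\beta=\prod_{j=1}^J\{y\in Y_\beta:\nu_y^\alpha(U_j)>1-\varepsilon\}.
\]
The set $U^\beta$ is open by (T2). Below, $\beta$ runs through a sequence increasing to $\alpha$.

Suppose $\lambda_\alpha(U_0\times U)>0$. By martingale convergence, $\lambda_\beta(U_0\times U^\beta)>0$ for some $\beta$. Almost surely there is then $g\in G$ with $g(a,y^{(\beta)})\in U_0\times U^\beta$. Take the first such $g$ in a fixed enumeration of $G$. By \eqref{cond}, we have $g(a,y^{(\alpha)})\in U_0\times U$ with probability at least $1-J\varepsilon$. As $\varepsilon$ is arbitrary, (G1) holds almost surely.

Suppose $\lambda_\alpha(X\times U)=0$. By Proposition~\ref{key}, the set $X\times U$ has conditional measure at least $1-J\varepsilon>0$ over $X\times U^\beta$. Hence $\lambda_\beta(X\times U^\beta)=0$, and almost surely $y^{(\beta)}\notin U^\beta$ for all $\beta$. On the other hand, \eqref{cond} and martingale convergence show that on the event $y^{(\alpha)}\in U$ we almost surely have $y^{(\beta)}\in U^\beta$ for large $\beta$. This event is therefore null, and (G2) holds almost surely.

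\smallskip\noindent\emph{The last extension.}
Fix a point $y$ that is good for $\lambda_\theta$, and choose $x\in X^J$ with law $\mu_{y_1}\times\dots\times\mu_{y_J}$. Note that
\[
\lambda=\int\delta_{x_0}\times\mu_{y'_1}\times\dots\times\mu_{y'_J}\dd\lambda_\theta(x_0,y').
\]
Almost surely each $x_j$ lies in the support of $\mu_{y_j}$. If $U_j\ni x_j$ is open, then $\{y'\in Y_\theta:\mu_{y'}(U_j)>0\}$ is an open neighborhood of $y_j$ by (T3). Thus (G2) for $y$ implies (G2) for $x$.

Let $O\subset X^{J+1}$ be open with $\lambda(O)>0$. By ergodicity, the open invariant set $GO$ has full measure. By (T3), the function
\[
(x_0,y')\mapsto(\delta_{x_0}\times\mu_{y'_1}\times\dots\times\mu_{y'_J})(GO)
\]
is lower semicontinuous. It is also invariant, and it equals $1$ almost everywhere. By (G1) for $y$, it equals $1$ at $(a,y)$. So the orbit of $(a,x)$ almost surely meets $O$, and $x$ is almost surely good.
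\end{proof}

\begin{proof}[Proof of Theorem~\ref{dyn}(ii)]
Let $v$ be as in Proposition~\ref{good}, and let $\rho$ be the image of $\lambda$ on $Y_\theta^{J+1}$. For $\lambda$-almost every point of $U_0\times\dots\times U_J$, with image $y$, we have $\mu_{y_j}(U_j)>0$ for all $j$. Hence $\tilde\rho(U_0\times\dots\times U_J)>0$. Let $x$ be good for $\tilde\rho$. Property (G1) provides the element $t$.

Let $U$ be an open neighborhood of $x$. By (G2) and stationarity, $\tilde\rho(U\times X)=\tilde\rho(X\times U)>0$. Given $n$, choose a finite $F\subset G$ with $|F|\,\tilde\rho(U\times X)>n$. The points lying in at least $n$ of the sets $g^{-1}(U\times X)$ with $g\in F$ form an open set of positive measure, which the orbit of $(a,x)$ meets. So this orbit enters $U\times X$ at least $n$ times. As $n$ is arbitrary, $(a,x_1,\dots,x_J)$ is an Erd\H{o}s progression.
\end{proof}

\section{Nilpotent groups}\label{sec:nil}

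In this section $G$ is nilpotent, except in the proof of Corollary~\ref{cor}. We begin with the last sentence of Theorem~\ref{fixed}.

\begin{lemma}\label{nilpow}
If $G/G^p[G,G]$ is finite for all primes $p\le k$, then a positive multiple of Haar measure on $\bG$ is $k$-admissible. Otherwise $\bG$ has no $k$-admissible measure.
\end{lemma}

\begin{proof}
If $G/G^p[G,G]$ is infinite, then $\bG$ has arbitrarily large finite quotients of exponent $p$, so its $p$th powers form a null set.

Assume the finiteness condition and let $j\le k$. The last nontrivial term of the lower central series of $G$ is a quotient of a tensor power of $G/[G,G]$, so its $j$th powers have finite index in it. Let $Q$ be a compact group with a dense image of $G$, and let $Z$ be the closure of the image of that term. Then $Z$ is central and $Z^j=\{z^j:z\in Z\}$ has finite index in $Z$. For continuous $f\ge0$, with average $\bar f$ over cosets of $Z$, we get
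\[
\int_Qf(v^j)\dd m(v)=\int_Q\int_Zf(v^jz^j)\dd m(z)\dd m(v)\le[Z:Z^j]\int_{Q/Z}\bar f(v^j)\dd m(v).
\]
Induction on the nilpotency class bounds this by a constant times $\int f\dd m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $G_0$ be a nilpotent subgroup of finite index. It is finitely generated, so by Lemma~\ref{nilpow} the $n$th powers in $\mathsf bG_0$ have positive measure for every $n$. The closure of $\iota(G_0)$ in $\bG$ is an open subgroup and a quotient of $\mathsf bG_0$. Hence Theorem~\ref{main} applies.
\end{proof}

We need two published results. Both are theorems about polynomial maps into nilpotent groups, and we state the special cases given by words. The first is Zorin-Kranich's extension~\cite{ZK} of a theorem of Walsh~\cite{Walsh}.

\begin{theorem}\label{walsh}
Let $w_1,\dots,w_r$ be group words in $N$ letters, and let $f_1,\dots,f_r$ be bounded functions on a measure preserving $G$-space. The averages of $\int\prod_if_i(w_i(b)x)\dd\mu(x)$ over $b\in G^N$ converge along every F{\o}lner sequence, and the limit does not depend on the sequence.
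\end{theorem}

Consequently all left invariant means on $G^N$ assign the same value to such a function of $b$. We denote this value by $\Av_b$. The second result is a case of the nilpotent Hales--Jewett theorem of Bergelson and Leibman~\cite{BL}.

\begin{theorem}\label{hj}
Let $F$ be the free nilpotent group of a given class on letters $b_{i,l}$, where $i\le N$ and $l\in\N$. For finite nonempty $I\subset\N$, let $b_I=(\prod_{l\in I}b_{i,l})_{i\le N}$, with the factors in increasing order. For every finite set $\cW$ of words in $N$ letters and every finite coloring of $F$, there are $h\in F$ and $I$ such that the elements $w(b_I)h$ with $w\in\cW$ all have the same color.
\end{theorem}

By compactness, once the number of colors is fixed, the pair $(h,I)$ can be taken from a fixed finite list. We feed this into Furstenberg's inductive scheme for multiple recurrence~\cite{F}, using the tower $Y_\alpha$ of Section~\ref{sec:dyn}.

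\begin{proposition}\label{sz}
For every $\alpha\le\theta$, every finite set $\cW$ of words and every $B\subset Y_\alpha$ of positive measure,
\[
\Av_b\,\nu_\alpha\Big(\bigcap_{w\in\cW}w(b)^{-1}B\Big)>0.
\]
\end{proposition}

\begin{proof}
We use induction on $\alpha$, viewing $Y_0$ as a skew product over the one-point space. We may assume that $\cW$ contains the empty word. If $\alpha$ is a limit ordinal, then $B'=\{y\in Y_\beta:\nu^\alpha_y(B)>1-1/(2|\cW|)\}$ has positive measure for some $\beta<\alpha$. The average for $B$ is at least half the average for $B'$.

Now let $B\subset Y\times L/H$, with cocycle $c$ and with the statement known for $(Y,\nu)$. By separability there is $C\subset L/H$ with $m(C)>0$ such that
\[
B'=\{y:m(B_y\triangle C)<\varepsilon\},\qquad\text{where }\varepsilon=\frac{m(C)}{4|\cW|},
\]
has positive measure. Partition $L$ into finitely many Borel cells, so small that $m(e'e^{-1}C\triangle C)<\varepsilon$ whenever $e$ and $e'$ lie in the same cell. Take the finite list of pairs $(h,I)$ for this number of colors and for the nilpotency class of $G$. Let $\cW'$ consist of the words $w(b_I)h$, with $w\in\cW$ and $(h,I)$ in the list.

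Substitute elements of $G$ for the letters, and suppose that $w'(b)y\in B'$ for all $w'\in\cW'$. Color each $h\in F$ by the cell containing $c(h(b),y)$. Theorem~\ref{hj} gives a pair $(h,I)$ in the list. Put $y'=h(b)y$. For every $w\in\cW$ we have $w(b_I)y'\in B'$, and
\[
c(w(b_I),y')=c(w(b_I)h(b),y)\,c(h(b),y)^{-1}
\]
moves $C$ by less than $\varepsilon$. So the section of $\bigcap_ww(b_I)^{-1}B$ over $y'$ has measure at least $m(C)-2\varepsilon|\cW|=m(C)/2$. Therefore
\[
\sum_{(h,I)}(\nu\times m)\Big(\bigcap_{w\in\cW}w(b_I)^{-1}B\Big)\ge\frac{m(C)}2\,\nu\Big(\bigcap_{w'\in\cW'}w'(b)^{-1}B'\Big).
\]
The right side has positive average by induction. The map $b\mapsto b_I$ sends left invariant means to left invariant means, so each term on the left has the average that we wish to show is positive.
\end{proof}

\begin{proof}[Proof that (ii) implies (i) in Theorem~\ref{fixed} for nilpotent $G$]
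Apply Proposition~\ref{corr}. By Lemma~\ref{nilpow}, Theorem~\ref{dyn}(ii) holds with $J=k$ for $m$-almost every $v\in K$. Fix a two-sided invariant mean $\mathsf M$ on $G$, write $x_b=(x,bx,\dots,b^kx)$, and define a measure $\Lambda$ on $X^{k+1}$ by
\[
\int F\dd\Lambda=\mathsf M_b\int F(x_b)\dd\mu(x)\qquad(F\in C(X^{k+1})).
\]
All the marginals involved equal $\mu$, so this formula extends to tensor products of bounded Borel functions. Since $gx_b=(gx)_{gbg^{-1}}$, the measure $\Lambda$ is a joining. Its image on $K^{k+1}$ is the law of $(z,zv,\dots,zv^k)$, with $z$ and $v$ independent and Haar distributed. The parameter $v$ is an invariant function. Hence almost every ergodic component of $\Lambda$ lies over a point $v$ to which Theorem~\ref{dyn}(ii) applies.

We next show that almost every component is stationary. Let $F$ and $F'$ be tensor products of continuous functions on $X^k$ and $X^{k+1}$ respectively. Put $F_-=F\otimes1$ and $F_+=1\otimes F$, and let $P$ be the projection onto the invariant functions in $L^2(\Lambda)$. By the mean ergodic theorem,
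\[
\int PF_\pm\cdot F'\dd\Lambda=\mathsf M_h\mathsf M_b\int F_\pm(hx_b)F'(x_b)\dd\mu(x).
\]
Both orders of the two means give left invariant means on $G^2$, so Theorem~\ref{walsh} lets us exchange them. Since $F_+(hx_b)=F_-(hbx_b)$ and $\mathsf M_h$ is right invariant, the two signs give the same value. Thus $PF_+=PF_-$, which proves the claim.

Finally, apply Proposition~\ref{sz} to $B=\{y\in Y_\theta:\mu_y(E)>0\}$ and the words $1,b,\dots,b^k$. It shows that a positive proportion of the components of $\Lambda$ have an image $\rho$ on $Y_\theta^{k+1}$ with $\rho(B^{k+1})>0$. For a typical such component, $\tilde\rho$ is an ergodic stationary joining with $\tilde\rho(E^{k+1})>0$. Theorem~\ref{dyn} and Lemma~\ref{greedy} give $t\in A$ and an injective $b$ with $tP_{\le k}(b)\subset A$.
\end{proof}

\end{document}
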